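\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\St}{Stab}
\DeclareMathOperator{\Map}{Map}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{conjecture}[definition]{Conjecture}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathfrak p}

\title{Generators and indices of quadratic arboreal images}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ferraguti and Pagano proved that the arboreal image of a post-critically infinite quadratic polynomial over a global field is not topologically finitely generated. We show that its $n$-th level needs at least $n/2-O(1)$ generators, and we prove the same bound for $x^d+c$ whenever the characteristic does not divide $d$. Next, we turn to Jones' finite index conjecture. For every eventually stable, post-critically infinite quadratic pair over a number field, we show that the $n$-th Galois group has index at most $2^{O(2^{n/2})}$ in the automorphism group of the truncated tree, whose order is $2^{2^n-1}$. The proofs use Runge's method and depend on no conjecture.
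\end{abstract}

\maketitle

\section{Introduction}

Dynamical Galois groups of polynomials with an infinite critical orbit are expected to be very large. Outside special families, this has proved hard to confirm without assuming a conjecture of $abc$ type, even in degree two. In this paper we give two unconditional quantitative results in this direction.

We first fix the setting. Let $K$ be a global field, $f\in K[x]$ and $\alpha\in K$. We write $f^n$ for the $n$-th iterate of $f$, $K_n(f,\alpha)$ for the splitting field of $f^n-\alpha$ and $G_n(f,\alpha)$ for its Galois group, and we put $G_\infty(f,\alpha)=\varprojlim G_n(f,\alpha)$. The polynomial $f$ is \emph{post-critically finite} (PCF) if its critical points have finite orbits, and \emph{post-critically infinite} otherwise. We mostly consider $f=x^d+c$, where $d\geq2$ is not divisible by the characteristic. In characteristic not $2$, every quadratic polynomial is $K$-conjugate to one of these. We set
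\[
c_n=f^n(0),\qquad c_{1,\alpha}=\alpha-c_1,\qquad c_{n,\alpha}=c_n-\alpha\quad(n\geq2),
\]
and call $\{c_n\}_{n\geq1}$ the post-critical orbit. If $d=2$ and $\alpha$ is outside this orbit, the iterated preimages of $\alpha$ form a regular rooted binary tree. Then $G_\infty(f,\alpha)$ is a closed subgroup of the automorphism group $\Omega_\infty$ of the tree, called the \emph{arboreal image}, and $G_n(f,\alpha)$ lies in the automorphism group $\Omega_n$ of the tree truncated at level $n$.

In this quadratic setting, Ferraguti and Pagano \cite[Theorem 2.6]{FP} proved that $G_\infty(f,\alpha)$ is topologically finitely generated exactly when $f$ is PCF, and exactly when the $c_{n,\alpha}$ span a finite dimensional subspace of $K^*/K^{*2}$. They applied this to abelian images, whose classification over number fields has since been completed \cite{FP26,JSX}. Their argument rests on Mordell's conjecture and provides no rate of growth. Our first result shows that the growth is at least linear. Let $\rk G$ denote the least number of generators of a finite group $G$.

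\begin{theorem}\label{thmA}
Let $K$ be a global field whose characteristic does not divide $d\geq2$, let $f=x^d+c\in K[x]$ be post-critically infinite and let $\alpha\in K$. There is a constant $C$ such that for every $n\geq1$
\[
\rk G_n(f,\alpha)\geq \frac n2-C .
\]
If $d=2$ and $\alpha$ is outside the post-critical orbit, then $c_{1,\alpha},\ldots,c_{n,\alpha}$ span a subspace of $K^*/K^{*2}$ of dimension at least $n/2-C$.
\end{theorem}

This dimension is at most $n=\rk\Omega_n$, so its order of growth is now determined. The proof needs neither Mordell's conjecture nor any discussion of isotriviality. As a consequence, finite generation characterizes the PCF polynomials $x^d+c$ for every prime power $d$ (Corollary \ref{equivalence}). No such characterization exists for arbitrary polynomials: in Proposition \ref{quintic} we exhibit a PCF quintic and a post-critically infinite quintic with the same, topologically finitely generated, dynamical Galois group.

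Our second result concerns Jones' conjecture \cite[Conjecture 3.11]{Jones}, whose open direction for quadratic polynomials over number fields is the following.

\begin{conjecture}\label{jones}
Let $K$ be a number field, let $f\in K[x]$ be quadratic and post-critically infinite, and let $\alpha\in K$ be neither periodic nor in the post-critical orbit. Then $[\Omega_n:G_n(f,\alpha)]$ is bounded.
\end{conjecture}

The conjecture is known for special families, such as those of Stoll \cite{Stoll,Stoll26}, and there are results conditional on the $abc$ and Vojta conjectures \cite{GNT,Juul}. For general unicritical pairs, Pagano \cite{Pagano} gave an unconditional lower bound for $|G_n(f,\alpha)|$ that is exponential in $n$, whereas $|\Omega_n|=2^{2^n-1}$. Recall that $(f,\alpha)$ is \emph{eventually stable} if the number of irreducible factors of $f^n-\alpha$ over $K$ is bounded. This condition is necessary for the index to be bounded.

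\begin{theorem}\label{thmB}
Let $K$ be a number field, let $f=x^2+c\in K[x]$ be post-critically infinite and let $\alpha\in K$ be outside the post-critical orbit. If $(f,\alpha)$ is eventually stable, then
\[
\log_2[\Omega_n:G_n(f,\alpha)]=O(2^{n/2}),\quad\text{that is,}\quad \log_2|G_n(f,\alpha)|=2^n-O(2^{n/2}).
\]
In particular this holds whenever $\alpha$ is not periodic and $c$ is integral at some prime above $2$.
\end{theorem}

We prove more precisely that, for some $k=n/2+O(1)$, the group $G_n(f,\alpha)$ contains the product of the commutator subgroups of the automorphism groups of all $2^k$ subtrees rooted at level $k$.

Both theorems fall short of Conjecture \ref{jones}, which predicts $n-O(1)$ in the quadratic case of Theorem \ref{thmA} for non-periodic $\alpha$, and $O(1)$ in Theorem \ref{thmB}. We also do not prove eventual stability in any new case. The factor $1/2$ has the same origin in the two statements. A relation modulo squares among the $c_j-\alpha$ with $m<j\leq n$ gives a point of height about $2^m$ on a curve $y^2=F(x)$ of degree about $2^{n-m}$. Runge's method controls such a point once its height exceeds a constant times the degree, that is, for $n\leq 2m-O(1)$.

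Section \ref{sec:gen} contains this argument and the proof of Theorem \ref{thmA}. In Section \ref{sec:index} we prove Theorem \ref{thmB}. Finally, in Section \ref{sec:non} we deduce new cases of \cite[Conjecture 1.4]{FP} and new families of subgroups of $\Omega_\infty$ that are not arboreal images.

\section{Generators of dynamical Galois groups}\label{sec:gen}

We equip the global field $K$ with its absolute values $|\cdot|_v$ and with weights $n_v>0$ for which the product formula holds. For a number field, $|\cdot|_v$ extends a standard absolute value of $\Q$ and $n_v=[K_v:\Q_v]/[K:\Q]$. The height of $z\in K$ is $h(z)=\sum_vn_v\log^+|z|_v$, and the height of a non-zero vector $(a_i)$ is $\sum_vn_v\log\max_i|a_i|_v$. We use two standard facts.
\begin{itemize}
\item Siegel's lemma \cite{BV,Thunder}: a system of $M$ homogeneous linear equations in $U>M$ unknowns, whose coefficients form a vector of height $h$, has a non-zero solution over $K$ of height at most $\frac{M}{U-M}(h+\log U)+O_K(1)$.
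\item For $f=x^d+c$, the limits $\lambda_v=\lim_m d^{-m}\log^+|c_m|_v$ exist, and $d^{-m}h(c_m)$ tends to $\lambda=\sum_vn_v\lambda_v$. If $f$ is post-critically infinite, then $\lambda>0$ by Northcott's theorem (see \cite[Chapter 3]{Silverman}).
\end{itemize}

Let $\ell$ be a prime different from the characteristic, and fix real numbers $r_v\geq1$, almost all equal to $1$. Put $B_v=4r_v$ if $v$ is archimedean and $B_v=r_v|\ell|_v^{-2}$ otherwise. For $z\in K$ let $S(z)=\{v:|z|_v>B_v\}$, so that
\begin{equation}\label{total}
\sum_{v\in S(z)}n_v\log|z|_v=h(z)+O(1).
\end{equation}
We call $F\in K[x]$ \emph{admissible} if it is monic of degree $\ell N$ with $N\geq1$ and, for every $v$, its roots in $\overline{K}_v$ have absolute value at most $r_v$. It then has a unique formal root $F^{1/\ell}=\sum_{k\geq0}b_kx^{N-k}$ with $b_k\in K$ and $b_0=1$, and
\begin{equation}\label{coeff}
|b_k|_v\leq B_v^k\quad(v\nmid\infty),\qquad |b_k|_v\leq 2^N(B_v/2)^k\quad(v\mid\infty).
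\end{equation}
Indeed $\sum b_kt^k=\prod_{F(\rho)=0}(1-\rho t)^{1/\ell}$. The first bound follows from $\ell^{2k}\binom{1/\ell}{k}\in\Z$, and the second from the majorant $(1-r_vt)^{-N}$. Thus $F^{1/\ell}(z)$ converges in $K_v$ for every $v\in S(z)$, and its value is multiplicative in $F$.

The next lemma is an instance of Runge's method \cite{Runge}, in the form given by Weil's decomposition theorem; see \cite{Bombieri,Levin}. We include a proof because we need a threshold that is linear in the degree.

\begin{lemma}\label{runge}
For every $\eta>0$ there is a constant $C$, depending only on $K$, $\ell$, $(r_v)$ and $\eta$, with the following property. Let $F$ be admissible of degree $\ell N$ and not an $\ell$-th power. Let $y,z\in K$ satisfy $y^\ell=F(z)$ and $h(z)\geq CN$. Let $S_+$ be the set of $v\in S(z)$ such that $y=F^{1/\ell}(z)$ in $K_v$, let $S_-=S(z)\setminus S_+$, and put $\Lambda_\pm=\sum_{v\in S_\pm}n_v\log|z|_v$. Then
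\[
\Lambda_+-\Lambda_-\leq\eta\,h(z).
\]
\end{lemma}

\begin{proof}
Fix an integer $A\geq\max(3,3/\eta)$. Implied constants will depend only on $K,\ell,(r_v)$ and $A$. We look for $P,Q\in K[x]$, not both zero, with $\deg P\leq AN$ and $\deg Q\leq(A-1)N$, such that in
\[
P+QF^{1/\ell}=\sum_{k\geq0}\gamma_kx^{AN-k}
\]
we have $\gamma_k=0$ for $k<(2A-2)N$. These are $(2A-2)N$ linear equations in $(2A-1)N+2$ unknowns, and by \eqref{coeff} their coefficients have height $O(N)$. Siegel's lemma gives a solution with $\sum_vn_v\log H_v=O(N)$, where $H_v$ is the largest $v$-adic absolute value of a coefficient of $P$ or $Q$.

Let $\xi=P(z)+Q(z)y$. The polynomial $(-P)^\ell-Q^\ell F$ is non-zero, since $F$ is not an $\ell$-th power. Its coefficients are bounded at $v$ by $H_v^\ell B_v^{O(N)}$, so it has height $O(N)$, and so do its roots. If $\xi=0$ then $z$ is such a root. Hence $\xi\neq0$ when $C$ is large.

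By \eqref{coeff}, $|\gamma_k|_v$ is at most $H_vB_v^k$ at a finite place and at most $(AN+2)2^NH_v(B_v/2)^k$ at an archimedean one. For $v\in S_+$ we estimate $\xi$ through the series $\sum\gamma_kz^{AN-k}$. At the other places we use the triangle inequality and $y^\ell=\prod_{F(\rho)=0}(z-\rho)$. This yields
\[
|\xi|_v\leq H_vB_v^{O(N)}\cdot
\begin{cases}
|z|_v^{-(A-2)N}& v\in S_+,\\
|z|_v^{AN}& v\in S_-,\\
1& v\notin S(z).
\end{cases}
\]
The product formula gives $(A-2)\Lambda_+\leq A\Lambda_-+O(1)$. Therefore $A(\Lambda_+-\Lambda_-)\leq 2h(z)+O(1)\leq3h(z)$ when $C$ is large.
\end{proof}

\begin{theorem}\label{window}
Let $K$ and $f$ be as in Theorem \ref{thmA}, let $\alpha\in K\setminus\{c\}$ and let $\ell$ be a prime dividing $d$. Let $s$ be the number of places of $K$ that are archimedean or poles of $c$. There is a constant $C$ such that, whenever $m<n\leq2m-C$, the elements $c_j-\alpha$ with $m<j\leq n$ are non-zero and span a subspace of $K^*/K^{*\ell}$ of dimension at least $n-m-s$.
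\end{theorem}

\begin{proof}
The assumptions force $m>C$, so we may suppose that $m$ is large. In particular $c_j\neq\alpha$ for $j>m$. Put $z=c_m$. For $w=(w_1,\ldots,w_{n-m})\in\{0,\ldots,\ell-1\}^{n-m}$ let
\[
F_w=\prod_i(f^i-\alpha)^{w_i},\qquad\text{so that}\qquad F_w(z)=\prod_i(c_{m+i}-\alpha)^{w_i}.
\]
Take $r_v=\max(1,|c|_v,|\alpha|_v)$ at finite places, and twice this at archimedean ones. The closed disc of radius $r_v$ contains $\alpha$ and its own preimage under $f$. So for $w\neq0$ the polynomial $F_w$ is admissible, with $N\leq2d^{n-m}\leq 2d^{m-C}$.

We check that $F_w$ is not an $\ell$-th power. The set $\bigcup_{i\geq1}f^{-i}(\alpha)$ cannot contain both $\alpha$ and $c$, since $c$ is not preperiodic. Moreover, every $\beta\neq c$ has $d$ distinct non-zero preimages. We can therefore choose $\beta_0=\alpha,\beta_1,\ldots$ with $f(\beta_i)=\beta_{i-1}$ and $\beta_i\notin\{0,c,\alpha\}$ for $i\geq1$. Then $\beta_i$ is a simple root of $f^i-\alpha$ and is not a root of $f^{i'}-\alpha$ for $i'<i$. If $i$ is the largest index with $w_i\neq0$, then $F_w$ vanishes to order $w_i$ at $\beta_i$, as required.

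Let $W\subseteq\F_\ell^{n-m}$ be the subspace of those $w$ for which $F_w(z)=y_w^\ell$ with $y_w\in K^*$. We have a homomorphism
\[
W\longrightarrow\Big(\prod_{v\in S(z)}\mu_\ell(K_v)\Big)\Big/\mu_\ell(K),\qquad w\longmapsto\big(y_w/F_w^{1/\ell}(z)\big)_v .
\]
Since $|S(z)|\leq s$, it is enough to show that it is injective. If $w\neq0$ is in the kernel, we can choose $y_w$ so that $S_-=\emptyset$. As $h(z)\geq\lambda d^m/2$, Lemma \ref{runge} applies with $\eta=1/2$ once $C$ is large. With \eqref{total} it gives $h(z)\leq h(z)/2+O(1)$, which is false for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Since $K_n(f,c)=K_{n-1}(f,0)$ and $c\neq0$, we may assume that $\alpha\neq c$. Let $\ell\mid d$ be prime, let $n$ be large and apply Theorem \ref{window} with $m=\lceil(n+C)/2\rceil$. The $c_j-\alpha$ with $m<j\leq n$ span a subspace $V\subseteq K^*/K^{*\ell}$ of dimension at least $n/2-O(1)$. This proves the second assertion.

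For $j\geq2$, let $\beta$ run over the roots of $f^{j-1}-\alpha$ with multiplicity, and choose $\beta'$ with $f(\beta')=\beta$ for each of them. Then
\[
c_j-\alpha=\prod_\beta(c-\beta)=(-1)^{d^{j-1}}\prod_\beta\beta'^{\,d}
\]
is a $d$-th power in $K_j(f,\alpha)$. So, writing $L=K_n(f,\alpha)$, the space $V$ lies in the kernel of $K^*/K^{*\ell}\to L^*/L^{*\ell}$. By Kummer theory this kernel is $H^1(G_n(f,\alpha),\mu_\ell(L))$. A cocycle is determined by its values on generators, and hence $\dim V\leq\rk G_n(f,\alpha)$.
\end{proof}

\begin{corollary}\label{equivalence}
Let $d$ be a power of a prime $\ell$, let $K$ be a global field of characteristic not $\ell$, let $f=x^d+c\in K[x]$ and let $\alpha\in K$. Then $G_\infty(f,\alpha)$ is topologically finitely generated if and only if $f$ is PCF.
\end{corollary}

\begin{proof}
One direction is Theorem \ref{thmA}. The other is well known (compare \cite[Section 3]{Jones}), and we recall the argument. Suppose that the post-critical orbit $P$ is finite. Let $S$ consist of the archimedean places, the divisors of $d$, the poles of $c$ and $\alpha$, and the places above which two distinct elements of $\{\alpha\}\cup P\cup f^{-1}(P)$ become congruent. Suppose that $f^j(\beta)=\alpha$ and that $\beta\equiv c$ at a place not above $S$. Descending induction on $i$ gives $f^i(\beta)=c_{i+1}$ for $0\leq i\leq j$, so $\beta=c$. Thus each $\beta-c$ is zero or an $S$-unit. It follows that the iterated preimages of $\alpha$ generate a pro-$\ell$ extension of $K(\mu_d)$ unramified outside $S$. It has finitely many subextensions of degree $\ell$, so its Galois group is topologically finitely generated. The same is then true of $G_\infty(f,\alpha)$.
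\end{proof}

We close the section by showing that some restriction on the polynomial is needed. For related computations of iterated wreath products of alternating groups, see \cite{BEK,KNR}.

\begin{proposition}\label{quintic}
Let $K=\Q(\sqrt5)$, $\alpha=7/11$ and $f_a=a(6x^5-15x^4+10x^3)$. Then $f_1$ is PCF and $f_2$ is not, but $G_\infty(f_1,\alpha)\cong G_\infty(f_2,\alpha)$, and this group is topologically generated by two elements.
\end{proposition}

\begin{proof}
Let $f=f_a$ with $a\in\{1,2\}$. We have $f'=30ax^2(x-1)^2$, $f(0)=0$ and $f(1)=a$. For $a=2$ the orbit $1,2,64,\ldots$ is infinite. The discriminant of $f-t$ is $5^5(6a)^4t^2(t-a)^2$, a square in $K(t)$. Hence $G_n=G_n(f,\alpha)$ embeds in the $n$-fold iterated wreath product of $A_5$. The inverse limit of these wreath products is topologically $2$-generated \cite{Bhatt}. So it suffices to show that $N=\ker(G_n\to G_{n-1})$ is all of $A_5^{5^{n-1}}$.

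The inertia groups above $7$ and $11$ are tame, hence cyclic. By the Newton polygon, a generator $\sigma$ of inertia above $11$ is a $5^n$-cycle. Modulo $7$ the orbit of $1$ avoids $0$. So $f^n-\alpha$ reduces to a polynomial with a root of multiplicity $3^n$ at $0$, whose other roots have multiplicity at most $3^{n-1}$. The local factor corresponding to $0$ is Eisenstein. Therefore the $3$-part $\tau$ of a generator of inertia above $7$ has one cycle of length $3^n$ at level $n$, and all its other cycles, at all levels up to $n$, are shorter. Thus $\tau^{3^{n-1}}$ lies in $N$, is a $3$-cycle in exactly $3^{n-1}$ coordinates and is trivial in the others. Also $\sigma^{5^{n-1}}\in N$ is a $5$-cycle in every coordinate.

It follows that $N$ surjects onto one factor $A_5$, and by transitivity onto all of them. A subdirect product of non-abelian simple groups is a product of diagonal subgroups, indexed by a partition of the coordinates. By transitivity the parts have a common size. This size divides both $5^{n-1}$ and $3^{n-1}$, so it is $1$.
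\end{proof}

\section{The index of arboreal images}\label{sec:index}

Theorem \ref{window} allows a bounded number of relations, and for Theorem \ref{thmB} we cannot afford any. Our first step is to show that a relation cannot have many independent Galois conjugates.

\begin{proposition}\label{norelation}
Let $E$ be a number field and let $f=x^2+c\in E[x]$ be post-critically infinite. There is an integer $\nu$ with the following property. Let $E'/E$ be a finite extension of degree at least $\nu$, let $\Sigma$ be the set of its $E$-embeddings in $\overline E$, and let $\mathcal G\subseteq E'[x]$ be a finite set of monic non-constant polynomials. Suppose that the polynomials $\sigma(g)\circ f^j$, for $\sigma\in\Sigma$, $g\in\mathcal G$ and $j\geq1$, are separable and pairwise coprime. Then there is a constant $C$ such that, for every $m$, the elements
\[
g(c_j),\qquad g\in\mathcal G,\quad m<j\leq2m-C,
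\]
are non-zero and linearly independent in $E'^*/E'^{*2}$.
\end{proposition}

\begin{proof}
For a place $v$ of $E$, the ratio $n_v\log^+|c_m|_v/h(c_m)$ tends to $n_v\lambda_v/\lambda$, and it vanishes identically for all but finitely many $v$. Let $\delta$ be the least non-zero limit, and choose $\nu$ with $2^{1-\nu}<\delta$.

Let $q=[E':E]$ and let $L$ be the Galois closure of $E'/E$. As in the proof of Theorem \ref{window}, choose radii $r_u$ at the places $u$ of $L$ so that all the $\sigma(g)\circ f^j$ are admissible. We take $r_u$ to depend only on the place of $E$ below $u$. Taking $C$ large, we may again assume that $m$ is large and that no $g(c_j)$ vanishes. Put $z=c_m$. A non-trivial relation gives $y\in E'$ with $y^2=F(z)$, where $F$ is a non-empty product of distinct polynomials $g\circ f^{j-m}$. Note that $\deg F=O(2^{m-C})$. For a place $u\in S(z)$ of $L$ and $\sigma\in\Sigma$ put
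\[
\varepsilon_u(\sigma)=\sigma(y)\big/\sigma(F)^{1/2}(z)\in\{\pm1\},
\]
computed in $L_u$. For a non-empty $I\subseteq\Sigma$, the polynomial $\prod_{\sigma\in I}\sigma(F)$ is separable, hence not a square. Apply Lemma \ref{runge} over $L$ to this polynomial and to both of $\pm\prod_{\sigma\in I}\sigma(y)$. For large $C$ we obtain
\[
\Big|\sum_{u\in S(z)}n_u\log|z|_u\prod_{\sigma\in I}\varepsilon_u(\sigma)\Big|\leq2^{-q-2}h(z).
\]
For $I=\emptyset$ the sum is $h(z)+O(1)$, by \eqref{total}. Let $S_1$ be the set of $u\in S(z)$ with $\varepsilon_u(\sigma)=1$ for all $\sigma$. The sum of $\prod_{\sigma\in I}\varepsilon_u(\sigma)$ over all $I$ is $2^q$ for $u\in S_1$ and $0$ otherwise. Hence
\[
2^{-q-1}\leq\frac1{h(z)}\sum_{u\in S_1}n_u\log|z|_u\leq2^{1-q}<\delta .
\]
As $z\in E$, we have $\varepsilon_{\tau u}(\tau\sigma)=\varepsilon_u(\sigma)$ for $\tau\in\gal(L/E)$. So $S_1$ consists of all the places above a certain set of places of $E$. As $m\to\infty$, the middle term is therefore either $o(1)$ or at least $\delta-o(1)$. This is a contradiction.
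\end{proof}

We now pass to group theory. Let $T$ be the rooted binary tree, $V_n$ its $n$-th level and $\partial T$ its space of rays. For a vertex $\beta$, let $V_n(\beta)$ be the set of its descendants of level $n$ and $\partial T_\beta$ the set of rays through it. For a set $B$ of vertices, $V_n(B)$ is the union of the $V_n(\beta)$. The section of an automorphism $g$ at a vertex $v$ is defined by $g(vw)=g(v)\,g|_v(w)$. Characters, and in particular signs of permutations, take values in $\F_2$.

Let $\phi_j(g)$ be the sign of $g$ on $V_j$. If $X\subseteq\partial T$ is open and closed, let $X_j$ be the set of vertices of level $j$ on its rays. For $g$ preserving $X$, let $\phi_j^X(g)$ be the sign of $g$ on $X_j$. We write $\phi_j^\beta$ when $X=\partial T_\beta$. A permutation that moves blocks of even size rigidly is even. This gives
\begin{equation}\label{sum}
\phi_j^\beta(g)=\sum_{v\in V_k(\beta)}\phi_{j-k}(g|_v)\qquad(k<j).
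\end{equation}
For the same reason, if a group permutes transitively some disjoint blocks of even size, then the sign on their union is the transfer of the sign character of the stabilizer of one block.

Recall that $\phi_1,\ldots,\phi_m$ identify the abelianization $\Omega_m/\Omega_m'$ with $\F_2^m$. So a subgroup on which they are independent is all of $\Omega_m$. Since transfer is additive, we get the following observation.
\begin{enumerate}
\item[(S)] Suppose that a group $U$ fixes $\beta$, is transitive on $V_k(\beta)$, and that $\phi^\beta_{k+1},\ldots,\phi^\beta_n$ are independent on $U$. Then for $v\in V_k(\beta)$, taking sections at $v$ maps $\St_U(v)$ onto $\Omega_{n-k}$.
\end{enumerate}

For $a\in\Omega_m'$ and $2\leq j\leq m$, put $\phi'_j(a)=\phi_{j-1}(a|_0)=\phi_{j-1}(a|_1)$. In a truncated tree, we let $R_v$ be the group of automorphisms supported below $v$ whose section at $v$ lies in the commutator subgroup. If $w$ descends from $v$, then $R_w\subseteq R_v$. The next lemma is standard: part (1) goes back to Kaloujnine \cite{Kal}, and part (2) is the double commutator argument used for branch groups \cite{Grig}.

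\begin{lemma}\label{basic}
\begin{enumerate}
\item The maps $\phi'_2,\ldots,\phi'_m$ identify $\Omega_m'/[\Omega_m',\Omega_m]$ with $\F_2^{m-1}$, and for $a,b\in\Omega_m$ we have $\phi'_j([a,b])=\phi_1(a)\phi_j(b)+\phi_j(a)\phi_1(b)$.
\item Let $N$ be a group of automorphisms of a truncated tree that moves a vertex $v$ and is normalized by $R_v$. Then $N\supseteq R_w$ for every $w$ two levels below $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The homomorphism $a\mapsto(\phi_{j-1}(a|_0),\phi_{j-1}(a|_1);\phi_1(a))$ to the dihedral group $\F_2\wr\F_2$ shows that $\phi_j'$ is a conjugation invariant character, and it gives the formula. Let $t_j$ swap the two subtrees below some vertex of level $j-1$. Modulo $[\Omega'_m,\Omega_m]$ the commutator is a bilinear map on $\Omega_m/\Omega_m'$, so the quotient is elementary abelian and generated by the $[t_i,t_j]$. For $i,j\geq2$ we may take $t_i$ and $t_j$ in different halves of the tree, so that they commute. The remaining generators satisfy $\phi'_i([t_1,t_j])=\delta_{ij}$.

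(2) Let $g\in N$ move $v$ and let $a,b\in R_v$. Then $[a,b]=[[a,g],b]\in N$. So it is enough to prove that $\Omega_m''$ contains $R_w$ for $w\in V_2$. By (1) we have $[\Omega'_m,\Omega_m]=R_0\times R_1$ for every $m$. The group $\Omega_m'$ contains $R_0$ and all diagonal elements $(a,a)$ with $a\in\Omega_{m-1}$. Taking commutators of these gives $R_{00}\times R_{01}\subseteq\Omega''_m$, and the other half is symmetric.
\end{proof}

The following lemma turns independence of characters into large subgroups.

\begin{lemma}\label{machine}
Let $G\subseteq\Omega_\infty$ be a closed subgroup, $B$ a $G$-invariant set of vertices of one level and $C$ a constant. Suppose that for every $\beta\in B$:
\begin{enumerate}[(i)]
\item $\St_G(\beta)$ is transitive on $\partial T_\beta$;
\item for all large $k$, the $\phi_j^\beta$ with $k<j\leq2k-C$ are independent on $\St_G(\beta)$;
\item for all large $k$, some element of $G$ acts non-trivially on $V_k(\beta)$ and trivially on $V_k(B\setminus\{\beta\})$.
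\end{enumerate}
Then for all large $n$ and $k=\lceil(n+C)/2\rceil$, the group induced by $G$ on $V_n(B)$ contains $\prod_{v\in V_k(B)}R_v$.
\end{lemma}

\begin{proof}
Let $H_k$ be the pointwise stabilizer of $V_k(B)$ in $G$ and let $A_k=\prod_{j>k}\F_2$. Consider the homomorphism
\[
\psi_k\colon H_k\to\Map(V_k(B),A_k),\qquad\psi_k(h)(v)=\big(\phi_{j-k}(h|_v)\big)_{j>k}.
\]
It carries conjugation to the permutation action, so its image is an $\F_2[G]$-submodule. Fix $\beta\in B$, put $U=\St_G(\beta)$ and let $\mathbf 1_k$ be the indicator function of $V_k(\beta)$. We call $u\in A_k$ \emph{attainable at level $k$} if $u\mathbf 1_k\in\psi_k(H_k)$. Throughout, $k$ is large.

\emph{Step 1: some $e_k\in\F_2[U]$ acts on functions on $V_k(B)$ by $\theta\mapsto\big(\sum_{v\in V_k(\beta)}\theta(v)\big)\mathbf 1_k$.}
The elements of $\F_2[U]$ that kill all functions supported outside $V_k(\beta)$ form a two-sided ideal. By (iii), its image in the endomorphism ring of $\Map(V_k(\beta),\F_2)$ is non-zero. The group $U\times U$ acts on this image by left and right multiplication, through a finite $2$-group, so it fixes a non-zero matrix. By (i), all entries of that matrix equal $1$.

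\emph{Step 2: a commutator formula.}
Let $\psi_k(h)=u\mathbf 1_k$, let $g\in U$ and put $\kappa=ghg^{-1}h^{-1}$. Then $\psi_k(\kappa)=0$, so all sections $\kappa|_v$ with $v\in V_k(B)$ lie in the closed commutator subgroup $\Omega'_\infty$. We claim that for $j\geq k+2$
\begin{equation}\label{comm}
\sum_{v\in V_k(\beta)}\phi'_{j-k}(\kappa|_v)=\phi^\beta_{k+1}(g)\,u_j+\phi^\beta_j(g)\,u_{k+1},
\end{equation}
and that the analogous sum over any other $U$-orbit in $V_k(B)$ is zero. Choose $a\in\Omega_\infty$ with $\phi_{j-k}(a)=u_j$ for all $j>k$, and for $v\in V_k(\beta)$ write $h|_v=b_va$ with $b_v\in\Omega_\infty'$. Then
\[
\kappa|_{g(v)}=\big(g|_v\,b_v\,g|_v^{-1}\big)\,[g|_v,a]\;b_{g(v)}^{-1}.
\]
Apply $\phi'_{j-k}$ and sum over $v$. The terms involving the $b_v$ cancel, and Lemma \ref{basic}(1) and \eqref{sum} give \eqref{comm}. On the other orbits the same computation applies with $a=1$.

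\emph{Step 3: for all large $k$ there is an attainable $u$ with $u_{k+1}=1$.}
The element $\kappa$ above lies in $H_{k+1}$, and $\psi_{k+1}(\kappa)$ is the pull-back of the function $v\mapsto(\phi'_{j-k}(\kappa|_v))_{j\geq k+2}$ on $V_k(B)$. Applying $e_k$, we see that the right-hand side of \eqref{comm} defines a vector $u'$ attainable at level $k+1$.

Start at a fixed large level $k$. By (ii) the $\phi_j^\beta$ span an infinite dimensional space, so one of them is non-zero at some element $h$ of the open subgroup $H_k$. By \eqref{sum}, $e_k\psi_k(h)$ provides a non-zero attainable $u$. If $u_{k+1}=0$, choose $g$ with $\phi^\beta_{k+1}(g)=1$; then $u'$ is $u$ with its first entry removed. After finitely many such moves we have $u_{k+1}=1$. From then on, choose $g$ with $\phi^\beta_{k+1}(g)=0$ and $\phi^\beta_{k+2}(g)=1$. This gives $u'_{k+2}=1$, and the claim follows by induction.

\emph{Step 4: conclusion.}
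Let $n$ and $k$ be as in the statement, let $Q=\prod_{v\in V_k(B)}R_v$, and let $Z$ be the intersection of $Q$ with the group induced by $G$. Both are normalized by $G$. Suppose that $Z\neq Q$. The characters of the $2$-group $Q$ that vanish on $Z$ then form a non-zero space, so one of them, $\chi\neq0$, is $G$-invariant. By (S) and Lemma \ref{basic}(1),
\[
\chi(a)=\sum_{v\in V_k(B)}\ \sum_{j=k+2}^nw_{v,j}\,\phi'_{j-k}(a|_v),
\]
where $w_{v,j}\in\F_2$ depends only on $j$ and on the $G$-orbit of $v$. Choose $\beta$ so that the common values $w_j=w_{v,j}$ for $v\in V_k(\beta)$ are not all zero. Take $u$ as in Step 3. By (ii) there is $g\in\St_G(\beta)$ with $\phi^\beta_{k+1}(g)=0$ and $\sum_jw_j\phi_j^\beta(g)=1$. Step 2 gives an element $\kappa\in Z$ with $\chi(\kappa)=1$, a contradiction.
\end{proof}

It remains to verify (iii), that is, to show that the action on one subtree is not determined by the action on the others. For this we recover vertices from the subgroups $R_v$, as in rigidity theorems for branch groups \cite{LN}. Note that if a closed subgroup has finitely many orbits on $\partial T$, then so does each of its open subgroups, and all these orbits are open and closed. A \emph{block} for a group $H$ is an open and closed set $Y\subseteq\partial T$ whose distinct $H$-translates are disjoint.

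\begin{proposition}\label{group}
Let $G\subseteq\Omega_\infty$ be a closed subgroup with finitely many orbits on $\partial T$. Suppose that for every open subgroup $H$ there is an integer $\nu(H)$ such that:
\begin{enumerate}
\item[$(*)$] for every block $Y$ for $H$ with at least $\nu(H)$ translates, there is a constant $C$ such that for all large $k$ the characters $\phi_j^X$, where $k<j\leq2k-C$ and $X$ runs over the orbits of $\St_H(Y)$ in $Y$, are independent on $\St_H(Y)$.
\end{enumerate}
Then for all large $n$ the image $G_n$ of $G$ in $\Omega_n$ contains $\prod_{v\in V_k}R_v$, where $k=n/2+O(1)$. Moreover $\log_2[\Omega_n:G_n]=O(2^{n/2})$.
\end{proposition}

\begin{proof}
Call a level \emph{deep} for an open subgroup $H$ if, for each of its vertices $\gamma$, the set $\partial T_\gamma$ lies in a single $H$-orbit and has at least $\nu(H)$ translates. All large levels are deep. For $\gamma$ at a deep level, $\St_H(\gamma)$ satisfies (i) and (ii) of Lemma \ref{machine}, the latter by $(*)$.

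Let $k_1\geq1$ be deep for $G$, let $H$ be the pointwise stabilizer of $V_{k_1}$, and let $k_2\geq k_1$ be deep for $H$. Choose $C_0$ so that $(*)$ holds with this constant for the following finitely many blocks: the blocks $\partial T_\beta$ for $G$ with $\beta\in V_{k_1}$, and the blocks for $H$ of the form $\partial T_\gamma$ or $\partial T_\gamma\cup X'$ with stabilizer $\St_H(\gamma)$, where $\gamma\in V_{k_2}$ and $X'$ is an orbit of $\St_H(\gamma)$. Let $n$ be large and put $k=\lceil(n+C_0)/2\rceil+2$.

For $\beta\in V_{k_1}$, let $H^\beta$ be the group induced by $H$ on $V_n(\beta)$ and let $N_\beta$ be the kernel of $H\to H^\beta$. Lemma \ref{machine} applies to $\St_G(\beta)$ and $B=\{\beta\}$, since (iii) then follows from (i). So the group induced by $\St_G(\beta)$ contains $R_v$ for $v\in V_{k-2}(\beta)$. Now $H$ is normal in $G$ and moves every vertex of large level. By Lemma \ref{basic}(2),
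\begin{equation}\label{rigid}
H^\beta\supseteq R_v\quad\text{for every descendant $v$ of $\beta$ of level at least $k$.}
\end{equation}

\emph{Claim. Fix $b\geq2$. If $n$ is large and $\beta\neq\beta'$ lie in $V_{k_1}$, then $N_{\beta'}$ moves every vertex of $V_{n-b}(\beta)$.}

Suppose not, and put $t=n-b$. Being normal in $H$, the group $N_{\beta'}$ fixes $X_t$ pointwise for some $H$-orbit $X\subseteq\partial T_\beta$. Hence $\Gamma=H^{\beta'}$ acts on the tree spanned by $X$, truncated at level $t$. We denote images under this action by a bar. The subgroup $Q=\prod_{v\in V_k(\beta')}R_v$ is normal in $\Gamma$, and $\log_2[\Gamma:Q]=O(n2^{n/2})$. On the other hand, by \eqref{rigid}, the logarithm to base $2$ of the order of the group induced on $X_{t-6}$ is at least
\[
|X_k|\,(2^{t-6-k}-1-n)\gg2^n .
\]
So $Q$ acts non-trivially on $X_{t-6}$, and by normality it moves every vertex there. By \eqref{rigid} and Lemma \ref{basic}(2), $\overline Q$ contains $R_\rho$, truncated at level $t$, for every $\rho\in X_{t-4}$.

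For $v\in V_k(\beta')$, let $D_v$ be the set of vertices of $X_{t-4}$ moved by $\overline{R_v}$. These sets cover $X_{t-4}$, have even cardinality and satisfy $gD_v=D_{g(v)}$ for $g\in H$. Let $\rho\in D_v$. Since $\overline{R_v}$ is normal in $\overline Q$, Lemma \ref{basic}(2) and $\Omega_2'\neq1$ show that it contains a non-trivial element supported below $\rho$. So every element of $\Gamma$ that centralizes $R_v$ fixes $\rho$. This applies to any element that fixes $v$ and has trivial section at $v$, and in particular to $R_w$ for $w\neq v$. We draw two conclusions. First, the $D_v$ are pairwise disjoint. Second, the action of $\St_H(v)$ on $D_v$ factors through the section map to $\Omega_{n-k}$, which is surjective by (S). Hence there are $w_j\in\F_2$ with
\begin{equation}\label{sign}
\operatorname{sign}(g\text{ on }D_v)=\sum_{k<j\leq n}w_j\,\phi_j^v(g)\qquad(g\in\St_H(v)).
\end{equation}

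Take $v$ with $D_v\neq\emptyset$, let $\gamma\in V_{k_2}$ be its ancestor and put $U=\St_H(\gamma)$. The map $X_{t-4}\to V_{k_2}$ that sends $D_w$ to the ancestor of $w$ is $H$-equivariant. Its fibre $\bigcup_{w\in V_k(\gamma)}D_w$ over $\gamma$ is therefore a $U$-orbit. As $n$ is large, the rays through this fibre form a single $U$-orbit $X'\subseteq\partial T_\beta$. The set $Y=\partial T_\gamma\cup X'$ is a block for $H$ with stabilizer $U$, so it has at least $\nu(H)$ translates. Transferring \eqref{sign} from $\St_H(v)$ to $U$ gives
\[
\phi^{X'}_{t-4}=\sum_{k<j\leq n}w_j\,\phi_j^\gamma\quad\text{on }U.
\]
Since $k<t-4\leq n\leq2k-C_0$, this contradicts $(*)$. The claim is proved.

Now fix $\beta\in V_{k_1}$ and $\rho\in V_{n-b+2}(\beta)$. By the claim, \eqref{rigid} and Lemma \ref{basic}(2), the image in $H^\beta$ of each of the $r=2^{k_1}-1$ groups $N_{\beta'}$ with $\beta'\neq\beta$ contains $R_\rho\cong\Omega'_{b-2}$. The iterated commutator of these normal subgroups lies in their intersection. Its image in $H^\beta$ contains the $r$-th term of the lower central series of $\Omega'_{b-2}$. This term is non-trivial if $b$ was chosen large in terms of $r$, because $\Omega_{b-2}'$ surjects onto $\Omega_{b-3}$. Thus $G$ and $B=V_{k_1}$ satisfy (iii), and Lemma \ref{machine} gives the first assertion.

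Finally, $\prod_{v\in V_k}R_v$ meets $\ker(\Omega_n\to\Omega_{n-1})$ in a subgroup of index $2^{2^k}$ of that kernel. So for large $n$
\[
\log_2[\Omega_n:G_n]\leq\log_2[\Omega_{n-1}:G_{n-1}]+2^{n/2+O(1)},
\]
and the second assertion follows by summing over $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Identify $T$ with the tree of preimages of $\alpha$ and put $G=G_\infty(f,\alpha)$. Eventual stability means that $G$ has finitely many orbits on $\partial T$. These orbits are open, so no ray is fixed and $\alpha$ is not periodic. Hence distinct levels of $T$ are disjoint subsets of $\overline K$.

We check $(*)$. Let $H$ be an open subgroup with fixed field $E$, and let $\nu(H)$ be the integer that Proposition \ref{norelation} attaches to $E$. Let $Y$ be a block with at least $\nu(H)$ translates and let $E'$ be the fixed field of $U=\St_H(Y)$, so that $[E':E]\geq\nu(H)$. Choose $k_0$ such that every $U$-orbit $X\subseteq Y$ is the set of all rays through $X_{k_0}$, and put
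\[
g_X=\prod_{\beta\in X_{k_0}}(x-\beta)\in E'[x].
\]
The roots of $\sigma(g_X)\circ f^j$ are simple, and they are the vertices of level $k_0+j$ of the corresponding translate of $X$. Since $Y$ is a block, the $g_X$ satisfy the hypothesis of Proposition \ref{norelation}.

Let $j\geq2$. The children of $\beta\in X_{k_0+j-1}$ are $\pm\sqrt{\beta-c}$. Choose one child of each such $\beta$, and let $\Delta$ be the product of the chosen children. An element $g\in U$ changes the sign of $\Delta$ exactly when $\phi^X_{k_0+j}(g)=1$. As $|X_{k_0+j-1}|$ is even,
\[
\Delta^2=\prod_{\beta\in X_{k_0+j-1}}(c-\beta)=g_X(f^{j-1}(c))=g_X(c_j).
\]
Thus $\phi^X_{k_0+j}$ is the quadratic character of $g_X(c_j)$ over $E'$. So $(*)$ follows from Proposition \ref{norelation}, and Proposition \ref{group} gives the bound.

The last assertion follows from a result of Jones and Levy \cite{JL}: if $c$ is integral at a prime $\p\mid2$ and $\alpha$ is not periodic, then $(f,\alpha)$ is eventually stable. We recall the short proof. If $v_\p(\alpha)<0$, the roots of $f^n-\alpha$ have valuation $v_\p(\alpha)/2^n$, so there are at most $|v_\p(\alpha)|$ irreducible factors. Otherwise, since $f$ permutes the residue field, there is $r\geq1$ such that $g=f^r(x+\alpha)-\alpha$ is congruent to $x^{2^r}$ modulo $\p$. Then $v_\p(g^n(0))=v_\p(g(0))<\infty$ for all $n$, while every non-constant monic factor of $g^n$ has constant term divisible by $\p$. So $f^{rn}-\alpha$ has at most $v_\p(g(0))$ irreducible factors. The number of factors of $f^n-\alpha$ is non-decreasing in $n$, and hence it is bounded.
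\end{proof}

\section{Non-realizable subgroups of \texorpdfstring{$\Omega_\infty$}{Omega}}\label{sec:non}

For a subset $J\subseteq\bigoplus_{j\geq1}\F_2$, let $M_J\subseteq\Omega_\infty$ be the common kernel of the characters $\sum_jw_j\phi_j$ with $w\in J$. Ferraguti and Pagano conjecture that, over a number field and for infinite $J$, an arboreal image can lie in $M_J$ only if $f$ is PCF or the base point is periodic \cite[Conjecture 1.4]{FP}. They prove this when the span of $J$ contains infinitely many vectors whose supports are arithmetic progressions of fixed length and difference. They also prove it, for $x^2+c$ with base point $0$, under a coprimality condition on the supports. The next condition involves only dimensions.

\begin{definition}
A subset $J$ is \emph{thick} if the dimension of the space of vectors in its span that are supported in $(m,2m]$ is unbounded as $m$ varies.
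\end{definition}

For example, $J$ is thick if its span meets $\F_2^n$ in dimension at least $(1/2+\epsilon)n$ for some $\epsilon>0$ and infinitely many $n$. A much sparser example consists of the vectors with support $\{4^k+i,\,4^k+k+i\}$ for $1\leq i\leq k$. Their span contains only finitely many progressions of any given length and difference.

\begin{corollary}
Let $J$ be thick, let $K$ be a global field of characteristic not $2$, let $f\in K[x]$ be quadratic and let $\alpha\in K$ be outside the post-critical orbit. If $G_\infty(f,\alpha)\subseteq M_J$, then $f$ is PCF. Moreover $G_\infty(f,\alpha)\neq M_J$.
\end{corollary}

\begin{proof}
We may assume that $f=x^2+c$. By \cite[Corollary 4.3]{FPC}, the inclusion says that $\prod_jc_{j,\alpha}^{w_j}$ is a square for every $w$ in the span of $J$. If $f$ is post-critically infinite, Theorem \ref{window} shows that the relations supported in $(m,2m]$ form a space of bounded dimension, contrary to thickness. The last assertion follows from Corollary \ref{equivalence}, because $M_J$ is not topologically finitely generated \cite[Lemma 4.2]{FP}.
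\end{proof}

Eventual stability can be read off from the arboreal image. So Theorem \ref{thmB} also gives a constraint that is stated in terms of the group alone.

\begin{corollary}
Let $G\subseteq\Omega_\infty$ be a closed subgroup with finitely many orbits on $\partial T$, and let $G_n$ be its image in $\Omega_n$. Suppose that $G$ is the arboreal image of a quadratic polynomial over a number field. Then either $G$ is topologically finitely generated, or
\[
\rk G_n\geq\frac n2-O(1)\qquad\text{and}\qquad\log_2[\Omega_n:G_n]=O(2^{n/2}).
\]
\end{corollary}

\begin{proof}
If the polynomial is PCF, apply Corollary \ref{equivalence}. Otherwise apply Theorems \ref{thmA} and \ref{thmB}.
\end{proof}

\end{document}
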